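# Recoil and the Orthogonality Catastrophe

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a particle of finite mass, weakly coupled to an infinite ideal Fermi gas in two or three dimensions, has a ground state that is not orthogonal to the Fermi sea. In three dimensions the same holds at low density for every bounded, integrable, repulsive potential. For smooth radial potentials at weak coupling, the quasiparticle residue behaves like $M^{-\gamma+o(1)}$ as the mass $M$ tends to infinity, where $\gamma$ is Anderson's exponent.

**Table of Contents**

- §I Introduction
  - The Bubble with Recoil
  - The Hamiltonian
  - The Residue
- §II Reduction to Bubble Estimates
  - Paths and Determinants
  - Bubble Bounds
  - Spreading of Paths
- §III Ladders and Bubbles
- §IV Heavy Impurities
- Appendix A: The Static Impurity
- References
- Notation

## I. Introduction

The subject of this paper is the Green's function of one impurity of mass $M$ moving through an infinite ideal Fermi gas at temperature zero. The space dimension is $d=2$ or $3$. The fermions are spinless, have dispersion relation $e(k)=\frac12(|k|^2-1)$, and interact with the impurity through a real potential $V$. The question is whether the Green's function has a pole at the bottom of the spectrum. If it does, the dressed impurity is a quasiparticle, the Fermi polaron. The residue $Z$ is then the squared overlap of its ground state with the undisturbed Fermi sea.

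For $M=\infty$ the overlap vanishes. This is Anderson's orthogonality catastrophe [A1], whose exponent was computed in [A2, ND]. Rigorous upper bounds on the overlap in large boxes are given in [GKM, GKMO]. For finite $M$, the catastrophe is expected to persist when $d=1$ [CZ], but to be removed by recoil when $d\ge2$ [GNRC, MRT, RK]. This expectation underlies the interpretation of experiments such as [SWSZ].

The mathematical literature on mobile impurities treats stability and energy bounds [GL, MS] and dynamics at high density [JMPP]. We know of no earlier proof that $Z>0$ for any finite mass and nonzero potential.

### The Bubble with Recoil

To second order in $V$, $-\log Z$ is formally the particle–hole bubble
$$
\int_{|p|>1>|k|}\frac{dp\,dk}{(2\pi)^{2d}}\ \frac{|\hat V(p-k)|^2}{\big[e(p)-e(k)+\frac1{2M}|p-k|^2\big]^2}
$$
The pairs of energy about $\omega$ fill a volume of order $\omega^2$. So, for $M=\infty$, all scales contribute equally and the integral diverges logarithmically. Recoil suppresses transfer momenta larger than $\sqrt{M\omega}$, and this leaves a fraction of order $(M\omega)^{(d-1)/2}$ of the pairs.

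Higher orders are harder. The impurity can scatter repeatedly on the same particle or hole, and each rung of such a ladder is again marginal. Furthermore, many overlapping loops may have to share a single recoil factor.

Feldman, Knörrer and Trubowitz [FKT] bounded the particle–hole ladders of an interacting Fermi gas by combining two effects. They compare the bubble with a factorized model, in which a sign cancellation removes the logarithm [FKT, Lemma I.1 and §III]. They also use the curvature of the Fermi surface to gain phase space [FKT, Appendix C]. We carry this idea over to ladders along the impurity line.

For an ultraviolet cutoff $\Lambda\ge2$, set
$$
C(\tau,x)=\int_{|k|\le\Lambda}\frac{dk}{(2\pi)^d}\,e^{ik\cdot x-\tau e(k)}
\begin{cases}1_{e(k)>0}&\text{if }\tau>0\\ -1_{e(k)<0}&\text{if }\tau<0\end{cases}
\qquad\qquad
\sigma(x)=\int_{|k|=1}\frac{dk}{(2\pi)^d}\,e^{ik\cdot x}
$$

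**Lemma I.1** *Uniformly in $x$, $\tau\ne0$ and $\Lambda$,*
$$
|\sigma(x)|\le \text{const}\,(1+|x|)^{-1/2}\qquad\qquad
\Big|C(\tau,x)-\frac{\sigma(x)}{\tau}\Big|\le \text{const}\,|\tau|^{-3/2}
$$

**Proof:** By stationary phase, $|\sigma(x)|+|\nabla\sigma(x)|\le\text{const}\,(1+|x|)^{-(d-1)/2}$. In polar coordinates
$$
C(\tau,x)=\operatorname{sgn}\tau\int_0^\infty e^{-|\tau|\omega}\,\sigma_{\omega\operatorname{sgn}\tau}(x)\,d\omega
$$
Here $\sigma_\omega(x)=r^{d-2}\sigma(rx)$ if $\omega=\frac12(r^2-1)$ with $0<r\le\Lambda$, and $\sigma_\omega=0$ otherwise. For $|\omega|\le\frac14$,
$$
|\sigma_\omega(x)-\sigma(x)|\le\text{const}\,\big(|\omega|+\min\{1,|\omega||x|\}(1+|x|)^{-1/2}\big)\le\text{const}\,|\omega|^{1/2}
$$
The final bound is trivial for $|\omega|>\frac14$. Now integrate over $\omega$. ∎

The model propagator $\sigma(x)/\tau$ is a product. Its time factor is odd, which will make the ladders converge along every path of the impurity. Its space factor decays, which will make the bubble summable over scales provided that the paths spread. The additional step needed here is a proof that they do spread in the interacting system.

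### The Hamiltonian

We work directly in the infinite system. Let $c_k,c_k^*$ be the annihilation and creation operators on the fermionic Fock space over $L^2(\mathbb R^d)$. The vacuum $\Omega$ represents the Fermi sea. Set $a_k=c_k$ for $|k|>1$, $a_k=c_k^*$ for $|k|<1$, and $\psi(x)=(2\pi)^{-d/2}\int e^{ik\cdot x}a_k\,dk$. Define
$$
T=\int|e(k)|\,c_k^*c_k\,dk\qquad
P_f=\int \operatorname{sgn}e(k)\ k\,c_k^*c_k\,dk\qquad
W=\int V(x):\!\psi^*(x)\psi(x)\!:dx
$$
The Wick ordering only subtracts a constant. In the frame of the impurity, the Hamiltonian at total momentum $P$ is
$$
H(P)=\tfrac1{2M}(P-P_f)^2+T+W
$$

**Hypothesis I.2** *We assume one of the following.*

*(W) Weak coupling. There is a nonzero function $w\ge0$ with $|V|\le w^2$. We set $\lambda=\|w^2\|_1+\|w^2\|_\infty$.*

*(D) Low density. The dimension is $3$ and $V(x)=k_F^{-2}U(x/k_F)$, with a fixed nonzero $U\ge0$ in $L^1\cap L^\infty$. We set $w=V^{1/2}$ and $\lambda=k_F^{1/2}$.*

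Case (D) describes the potential $U$ in a gas with Fermi momentum $k_F$, after rescaling lengths. The symbol "const" stands for positive numbers that depend only on $d$ and, in case (D), on $U$. We always take $\lambda$ small.

The part of $\psi(x)$ with $|k|\le2$ is a bounded operator. The part with $|k|>r\ge2$ obeys $\int\|\psi_{>r}(x)\Phi\|^2dx\le4r^{-2}\langle\Phi,T\Phi\rangle$. Hence $\pm W\le\text{const}\,(\|V\|_1+\|V\|_\infty)(T+1)$. In case (D), $W$ is also bounded below. So in both cases $H(P)$ is self-adjoint and bounded below as a form sum.

Let $W_\Lambda$ be the bounded operator obtained by restricting $\psi$ to $|k|\le\Lambda$, and let $H_\Lambda(P)$ be the corresponding Hamiltonian. The same estimates give $\pm(W-W_\Lambda)\le O(\Lambda^{-1})(T+1)$. Therefore $e^{-tH_\Lambda(P)}\to e^{-tH(P)}$ as $\Lambda\to\infty$. All of this applies to $M=\infty$ too.

### The Residue

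**Definition I.3** Let $\mu$ be the spectral measure of $H(0)$ in the vector $\Omega$. Set
$$
G(t)=\langle\Omega,e^{-tH(0)}\Omega\rangle\qquad E=\inf\operatorname{supp}\mu\qquad Z=\mu(\{E\})
$$

For $V=0$ the spectrum of $H(0)$ is $[0,\infty)$. So there is no gap to protect the ground state.

**Theorem I.4** *There is $\lambda_0>0$ such that, under Hypothesis I.2 with $\lambda\le\lambda_0$, the following hold for every $0<M<\infty$.*

*a) $Z>0$. More precisely,*
$$
Z\ge(2+M)^{-\text{const}\,\lambda^2}\ \text{ in case (W)}\qquad\qquad
Z\ge\text{const}\,(2+M)^{-\text{const}\,\lambda^2}\ \text{ in case (D)}
$$

*b) $H(P)\ge E$ for all $P\in\mathbb R^d$.*

*Thus $H(0)$ has a normalized ground state $\Psi$, with $|\langle\Omega,\Psi\rangle|^2=Z$.*

**Theorem I.5** *Let $V\in C^2_0(\mathbb R^d)$ be radial and obey (W) with $w^2=|V|+|\nabla V|$ and $\lambda\le\lambda_0$. Let $\delta_1,\delta_2,\dots\in(-\frac\pi2,\frac\pi2)$ be the phase shifts of $-\frac12\Delta+V$ at the Fermi energy, repeated according to multiplicity. Then*
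$$
\lim_{M\to\infty}\frac{\log Z}{\log M}=-\gamma\qquad\text{where}\qquad\gamma=\sum_j\Big(\frac{\delta_j}{\pi}\Big)^2
$$

**Remark I.6** Theorem I.5 says that the recoil energy $1/M$ takes the place of the infrared cutoff in Anderson's formula. We do not treat the multiplicity of $E$, the effective mass, overlaps in finite boxes, or zero range interactions.

Theorem I.4 is proven at the end of §II, assuming the bubble bound, Theorem II.4. That bound is proven in §III. Theorem I.5 is proven in §IV, using the static exponent computed in Appendix A.

## II. Reduction to Bubble Estimates

### Paths and Determinants

We use a criterion familiar from Nelson's model [LMS].

**Lemma II.1** $\ Z=\lim_{t\to\infty}G(t)^2/G(2t)$.

**Proof:** The function $g(t)=e^{Et}G(t)$ tends to $Z$. This settles the case $Z>0$. In general, for $\epsilon>0$,
$$
g(t)\le\mu([E,E+\epsilon])^{1/2}g(2t)^{1/2}+e^{-\epsilon t}\qquad\qquad g(2t)\ge e^{-\epsilon t}\mu([E,E+\tfrac\epsilon2])
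$$
Hence $\limsup g(t)^2/g(2t)\le\mu([E,E+\epsilon])$, which settles the case $Z=0$. ∎

We now fix $\Lambda$. All bounds will be uniform in it. As in [ND, RK], the impurity is regarded as a time dependent potential.

**Definition II.2** Let $I$ be a bounded interval and $X:I\to\mathbb R^d$ a continuous path.

i) $U_I(X)$ is the time ordered exponential of $-\int_I(T+W_{\Lambda,X_s})\,ds$, where $W_{\Lambda,y}$ is $W_\Lambda$ with $V$ replaced by $V(\cdot-y)$. We set $D_I(X)=\langle\Omega,U_I(X)\Omega\rangle$.

ii) Let $w_s=w(\cdot-X_s)$, and let $C(\tau)$ be convolution with $C(\tau,\cdot)$. The operator $K$ on $L^2(I;L^2(\mathbb R^d))$ has kernel
$$
K(s,s')=w_s\,C(s-s')\,w_{s'}
$$
iii) $Q=\vartheta K$, where $\vartheta$ is multiplication by $(V/w^2)(x-X_s)$, with the convention $0/0=1$.

By translation invariance, $D_I(X)$ depends only on the increments of $X$ in $I$. Let $\mathbb E$ denote expectation for Brownian motion with $X_0=0$ and variance $|s|/M$ in each coordinate.

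**Lemma II.3** *$D_I(X)=\det_2(1+Q)$, and*
$$
\langle\Phi,e^{-tH_\Lambda(P)}\Phi\rangle=\mathbb E\Big[e^{-iP\cdot X_t}\big\langle e^{-iX_t\cdot P_f}\Phi,\ U_{[0,t]}(X)\Phi\big\rangle\Big]\tag{II.1}
$$

**Proof:** Expand $e^{-tH_\Lambda(P)}$ in its norm convergent Dyson series in $W_\Lambda$. Insert $e^{-s(P-P_f)^2/2M}=\mathbb E\,e^{-i(P-P_f)\cdot X_s}$ and $e^{-iy\cdot P_f}W_\Lambda e^{iy\cdot P_f}=W_{\Lambda,y}$. This gives (II.1). By Wick's theorem,
$$
D_I(X)=\sum_{n\ge0}\frac1{n!}\int\prod_{i=1}^n ds_i\,dx_i\,V(x_i-X_{s_i})\ \det\big[(1-\delta_{ij})\,C(s_i-s_j,x_i-x_j)\big]
$$
Since $C$ is bounded for fixed $\Lambda$, $Q$ is Hilbert–Schmidt. The series is Hilbert's formula for its regularized determinant [S, Chapter 9]. ∎

### Bubble Bounds

Set
$$
\eta(y)=\|w\|_2^{-4}\iint\frac{w(x)^2\,w(x')^2}{1+|y+x-x'|}\,dx\,dx'
$$
Then $\eta$ is even and $0\le\eta\le1$. If a random vector $Y$ has density at most $m$, then splitting the integral at radius $m^{-1/d}$ gives
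$$
\text{the mean of }\eta(Y)\text{ is at most const}\ m^{1/d}\tag{II.2}
$$

**Theorem II.4 (Bubble Bound)** *The following hold for all continuous paths $X$.*

*a) $D_I(X)>0$, so that $F_I=\log D_I$ is real. If $|I|\le3$, then $|F_I|\le\text{const}$.*

*b) Let $I_1,I_2,I_3$ be consecutive intervals, with $|I_2|\ge1$ or $I_2=\emptyset$, and set*
$$
\Theta(I_1,I_2,I_3)=F_{I_1\cup I_2\cup I_3}-F_{I_1\cup I_2}-F_{I_2\cup I_3}+F_{I_2}
$$
*Then*
$$
|\Theta(I_1,I_2,I_3)|\le\text{const}\,\lambda^2\bigg(1+\iint_{\substack{s\in I_1,\ s'\in I_3\\ s'-s\ge1}}\frac{\eta(X_{s'}-X_s)}{(s'-s)^2}\,ds\,ds'\bigg)
$$
*In case (D) with $I_2=\emptyset$, a constant is to be added to the right hand side.*

*c) Let $\Phi=c^*(f_1)\cdots c^*(f_n)\Omega$, where each $f_i$ is bounded, has compact support, and vanishes either inside or outside the Fermi ball. There is a number $c_\Phi$, independent of $I,X,y,\Lambda$, such that*
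$$
|\langle e^{-iy\cdot P_f}\Phi,U_I(X)\Phi\rangle|\le c_\Phi\,D_I(X)
$$

Since $\eta\le1$, part b implies, with the same proviso,
$$
|\Theta(I_1,I_2,I_3)|\le\text{const}\,\lambda^2\log\Big(2+\frac{\min\{|I_1|,|I_3|\}}{\max\{|I_2|,1\}}\Big)\tag{II.3}
$$

### Spreading of Paths

**Definition II.5**

i) $\nu_I$ is the probability measure on increments in $I$ whose density with respect to Wiener measure is proportional to $D_I(X)$.

ii) Let $\tau\ge1$. Condition $\nu_{[0,3\tau]}$ on the increments in $[0,\tau]$ and $[2\tau,3\tau]$, by freezing them in $D_{[0,3\tau]}$. Let $m(\tau)$ be the supremum, over all frozen continuous paths, of the $L^\infty$ norm of the density of $X_{2\tau}-X_\tau$.

We use the following inequality from [BC], a consequence of Young's inequality with sharp constants. If $n$ independent random vectors in $\mathbb R^d$ have densities bounded by $m$, then their sum has density bounded by $(3/n)^{d/2}m$.

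**Proposition II.6** *For all $\tau\ge1$, $\ m(201\,\tau)\le201^{-d/4}\,m(\tau)$.*

**Proof:** Let $n=100$ and $L=(2n+1)\tau$. Divide $[L,2L]$ into consecutive intervals $A_0,B_1,A_1,\dots,B_n,A_n$ of length $\tau$. Set $J_i=A_{i-1}\cup B_i\cup A_i$, and let $N_i$ be the interval from $0$ to the right end of $A_i$. By (II.3), with middle intervals $A_{i-1}$ and $A_n$ respectively,
$$
\begin{aligned}
F_{N_i}&=F_{N_{i-1}}+F_{J_i}-F_{A_{i-1}}+O(\lambda^2)\\
F_{[0,3L]}&=F_{N_n}+F_{A_n\cup[2L,3L]}-F_{A_n}+O(\lambda^2)
\end{aligned}
$$
Consequently
$$
F_{[0,3L]}=\sum_{i=1}^nF_{J_i}+F'+O(\lambda^2)
$$
where $F'$ does not depend on the increments in $B_1,\dots,B_n$. The error is uniform in $X$ and $\tau$.

Freeze all increments outside $B_1\cup\dots\cup B_n$. Then $F_{J_i}$ depends only on the increments in $B_i$. So the conditional law has density at most $e^{\text{const}\,\lambda^2}$ with respect to a product of $n$ laws of the kind appearing in Definition II.5.ii.

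The vector $X_{2L}-X_L$ is a frozen vector plus the sum of the displacements across the $B_i$'s. Its conditional density is therefore at most
$$
e^{\text{const}\,\lambda^2}\big(\tfrac3{100}\big)^{d/2}m(\tau)\le201^{-d/4}m(\tau)
$$
if $\lambda$ is small. Now average over the increments in $A_0,\dots,A_n$. ∎

**Corollary II.7** *Let $\tau_0\ge1$ and $3\tau_0\le s\le t$. The density of $X_s-X_0$ under $\nu_{[0,t]}$ is at most $\text{const}\ m(\tau_0)\,(\tau_0/s)^{d/4}$. The same holds for $X_0-X_{-s}$ under $\nu_{[-t,0]}$.*

**Proof:** Choose $\tau=201^j\tau_0$ with $3\tau\le s<603\,\tau$. By (II.3),
$$
F_{[0,t]}=F_{[0,3\tau]}+F_{[2\tau,t]}-F_{[2\tau,3\tau]}+O(\lambda^2)
$$
uniformly in $t$. The second and third terms do not depend on the increments in $[\tau,2\tau]$. Given all other increments, $X_s-X_0$ therefore has density at most $\text{const}\ m(\tau)$. Apply Proposition II.6. The argument on $[-t,0]$ is the mirror image. ∎

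Let $\mathbb E_t$ denote expectation with respect to $\nu_{[-t,0]}\otimes\nu_{[0,t]}$. For $j\ge0$, set
$$
\eta_j=\iint_{\substack{-t<s<0<s'<t\\ 2^j\le s'-s<2^{j+1}}}\frac{\eta(X_{s'}-X_s)}{(s'-s)^2}\,ds\,ds'\ \in[0,1]
$$

**Lemma II.8** *Let $\tau_0\ge1$, and let $J$ be the smallest integer with $2^J\ge6\tau_0\max\{1,m(\tau_0)^{4/d}\}$. For all $t>0$, $0\le j_0\le J$ and $0\le\beta\le\frac1{10}$,*
$$
\mathbb E_t\exp\Big(\beta\sum_{j\ge j_0}\eta_j\Big)\le e^{\beta(J-j_0+\text{const})}
$$

**Proof:** Let $j\ge J$. In the integral defining $\eta_j$, one of $|s|$ and $s'$ is at least $2^{j-1}\ge3\tau_0$. The two halves of the path are independent. So Corollary II.7 and (II.2) give $\mathbb E_t\,\eta_j\le\text{const}\,2^{-(j-J)/4}$. By telescoping,
$$
\exp\Big(\beta\sum_{j\ge J}\eta_j\Big)\le1+\sum_{j\ge J}e^{\beta(j-J+1)}\beta\,\eta_j
$$
As $e^{1/10}<2^{1/4}$, the expectation is at most $1+\text{const}\,\beta$. For $j<J$, use $\eta_j\le1$. ∎

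**Proof of Theorem I.4** (assuming Theorem II.4):

a) Set $G_\Lambda(t)=\langle\Omega,e^{-tH_\Lambda(0)}\Omega\rangle$ and $\Delta_t=F_{[-t,t]}-F_{[-t,0]}-F_{[0,t]}$. By (II.1) and the independence of Brownian increments,
$$
\frac{G_\Lambda(2t)}{G_\Lambda(t)^2}=\mathbb E_t\,e^{\Delta_t}\tag{II.4}
$$
In case (W), Theorem II.4.b with $I_2=\emptyset$ gives $\Delta_t\le\text{const}\,\lambda^2(1+\sum_{j\ge0}\eta_j)$.

By Theorem II.4.a, $m(1)\le\text{const}\,M^{d/2}$. Apply Lemma II.8 with $\tau_0=1$ and $j_0=0$. Then $J\le\text{const}\,\log(2+M)$, so (II.4) is at most $(2+M)^{\text{const}\,\lambda^2}$. In case (D) there is an additional constant factor. Let $\Lambda\to\infty$, then $t\to\infty$, and use Lemma II.1.

b) Let $\Phi$ be as in Theorem II.4.c. By (II.1), after letting $\Lambda\to\infty$,
$$
\langle\Phi,e^{-tH(P)}\Phi\rangle\le c_\Phi\,G(t)\le c_\Phi\,e^{-Et}
$$
So $\Phi$ lies in the spectral subspace of $H(P)$ for $[E,\infty)$. These vectors span a dense subspace.

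Finally, take $\Psi=Z^{-1/2}\,1_{\{E\}}(H(0))\,\Omega$. ∎

## III. Ladders and Bubbles

This section contains the proof of Theorem II.4. The powers of $Q$ are the ladders in which one fermion line meets the impurity repeatedly. Taking absolute values of $C$ would cost a factor $\log|I|$ for each rung. The sign of $1/\tau$ removes this factor.

**Lemma III.1 (Ladder Bound)** *For all $I$ and $X$, we have $\|K\|\le\text{const}\,\lambda$ in case (W). In case (D), we have $\|K\|\le\text{const}$ and $\operatorname{Re}K\ge-\text{const}\,\lambda^2$. In both cases, for all functions $0\le\theta(s)\le1$,*
$$
\|(1+\theta Q)^{-1}\|+\|(1+Q\theta)^{-1}\|\le\text{const}\tag{III.1}
$$

**Proof:** Write $\tau=s-s'$ and split $K(s,s')$ into three parts.

The first is the part with $|\tau|<1$. Since $\|C(\tau)\|\le1$, it defines an operator of norm at most $2\|w\|_\infty^2$.

The second is the part with $|\tau|\ge1$ and $C$ replaced by $C-\sigma/\tau$. By Lemma I.1, its Hilbert–Schmidt norm on $L^2(\mathbb R^d)$ is at most $\text{const}\,\|w\|_2^2|\tau|^{-3/2}$. This is integrable in $\tau$.

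The third is the model kernel
$$
\Gamma_s^*\ \frac{1_{|\tau|\ge1}}{\tau}\ \Gamma_{s'}\qquad\text{where}\qquad
(\Gamma_sf)(k)=(2\pi)^{-d/2}\int e^{-ik\cdot x}w_s(x)f(x)\,dx,\quad|k|=1
$$
As an operator into $L^2(S^{d-1})$, $\Gamma_s$ obeys $\|\Gamma_s\|^2\le\text{const}\,\|w\|_2^2$. The Fourier transform of $1_{|\tau|\ge1}/\tau$ is $2i\int_1^\infty\frac{\sin\omega\tau}{\tau}d\tau$, which is bounded. By Plancherel's theorem, the third part has norm at most $\text{const}\,\|w\|_2^2$. This proves the lemma in case (W).

In case (D), $Q=K$. Split $C=C_<+C_>$ at $|k|=2$, and split $K$ accordingly. The function $C_<(\tau,x)$ is bounded. So the argument above gives $\|K_<\|\le\text{const}\,\|w\|_2^2\le\text{const}\,k_F$.

On $L^2(\mathbb R^{1+3})$, $C_>$ is the Fourier multiplier $1_{2<|k|\le\Lambda}\,(e(k)-i\omega)^{-1}$. It has nonnegative real part and modulus at most $\text{const}\,|k|^{-2}$. Hence $\operatorname{Re}K_>\ge0$. By Sobolev's inequality,
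$$
\|K_>\|\le\text{const}\,\|V\|_{3/2}=\text{const}\,\|U\|_{3/2}
$$
Now (III.1) follows from
$$
(1+\theta K)^{-1}=1-\theta^{1/2}(1+\theta^{1/2}K\theta^{1/2})^{-1}\theta^{1/2}K
$$
and the same identity for $K^*$. ∎

**Lemma III.2** *Let $\tau=s-s'$. If $|\tau|\ge1$,*
$$
\|K(s,s')\|_{HS}^2\le\text{const}\,\|w\|_2^4\,\big(\eta(X_s-X_{s'})\,\tau^{-2}+|\tau|^{-3}\big)
$$
*If $|\tau|\le1$,*
$$
\|K(s,s')\|_{HS}^2\le h(\tau):=\text{const}\,\min\big\{\|w\|_2^2\|w\|_\infty^2|\tau|^{-3/2},\ \|w\|_2^4|\tau|^{-3}\big\}
$$
*Furthermore $\int_{-1}^1\tau^2h\le\text{const}\,\lambda^2$. The integral $\int_{-1}^1|\tau|\,h$ is at most $\text{const}\,\lambda^2$ in case (W) and at most $\text{const}$ in case (D).*

**Proof:** The bounds with $\|w\|_2^4$ follow from Lemma I.1. The remaining one follows from $\int|C(\tau,x)|^2dx\le\text{const}\,|\tau|^{-d/2}$ for $|\tau|\le1$. In case (D), $h\le\text{const}\,\min\{k_F^{-1}|\tau|^{-3/2},k_F^2|\tau|^{-3}\}$, and we split the integrals at $|\tau|=k_F^2$. ∎

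The next lemma writes $\Theta$ as a single particle–hole bubble whose two lines carry the summed ladders. It is stated for general $Q$, for use in Appendix A.

**Lemma III.3** *Let $\mathcal H$ be a Hilbert space, and let $Q$ be a Hilbert–Schmidt operator on $L^2(I_1\cup I_2\cup I_3;\mathcal H)$ obeying (III.1). Define $\Theta$ using $F_I=\log\det_2(1+1_IQ)$. Let $\chi(s)$ be a bounded function that is $0$ on $I_1$ and $1$ on $I_3$. Set*
$$
\theta=a1_{I_1}+1_{I_2}+b1_{I_3}\qquad\qquad R=(1+Q\theta)^{-1}[\chi,Q](1+\theta Q)^{-1}
$$
*Then*
$$
\Theta=\int_0^1\!\!\int_0^1\operatorname{tr}\big(1_{I_1}R\,1_{I_3}R\big)\,da\,db\tag{III.2}
$$
*In particular, $|\Theta|\le\text{const}\,\|[\chi,Q]\|_{HS}^2$.*

**Proof:** $\Theta$ is the integral of $\partial_a\partial_b\log\det_2(1+\theta Q)$ over the unit square. With $S=Q(1+\theta Q)^{-1}$, this derivative is $-\operatorname{tr}(1_{I_1}S1_{I_3}S)$. Since $\chi$ commutes with $\theta$, we have $[\chi,S]=R$. Hence $1_{I_1}S1_{I_3}=-1_{I_1}R1_{I_3}$ and $1_{I_3}S1_{I_1}=1_{I_3}R1_{I_1}$. ∎

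**Proof of Theorem II.4:**

a) The kernel of $Q$ is real. By (III.1), $\det_2(1+zQ)\ne0$ for $0\le z\le1$. Hence $D_I>0$.

Now let $I\subset[0,3]$. Write
$$
C(\tau)=1_{\tau>0}\,1_{|k|\le\Lambda}\,e^{-\tau e(k)}-1_{|k|<1}\,e^{-\tau e(k)}
$$
and correspondingly $K=K_1-K_2$. The operator $K_1$ is retarded, so all terms but the first vanish in Hilbert's series, and $\det_2(1+\vartheta K_1)=1$.

The operator $K_2$ is an integral over $|k|<1$ of rank one operators. So its trace norm is at most $\text{const}\,\|w\|_2^2$, which is small. Consequently $(1+Q+z\vartheta K_2)^{-1}$ is uniformly bounded for $0\le z\le1$, and
$$
|F_I|=\Big|\int_0^1\operatorname{tr}\Big[\big((1+Q+z\vartheta K_2)^{-1}-1\big)\vartheta K_2\Big]dz\Big|\le\text{const}
$$

b) Apply Lemma III.3, with $\chi$ linear on $I_2$. We have
$$
\|[\chi,Q]\|_{HS}^2\le\iint|\chi(s)-\chi(s')|^2\,\|K(s,s')\|^2_{HS}\,ds\,ds'
$$
and we use Lemma III.2.

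If $I_2=\emptyset$, the pairs with $|\tau|\le1$ contribute at most $\int_{-1}^1|\tau|\,h$. If $|I_2|\ge1$, they contribute at most $\text{const}\int_{-1}^1\tau^2h$.

The pairs with $|\tau|\ge1$ and one point in $I_2$ contribute at most
$$
\text{const}\,\lambda^2\,|I_2|\int\min\{1,\tau^2|I_2|^{-2}\}\,\tau^{-2}d\tau\le\text{const}\,\lambda^2
$$
The pairs with $|\tau|\ge1$ and one point in each of $I_1$ and $I_3$ give the stated integral, plus $O(\lambda^2)$ from the term $|\tau|^{-3}$.

c) The matrix element is a vacuum expectation with $n$ fields inserted at each end of $I$. By Wick's theorem it equals $D_I(X)$ times, up to sign, an $n\times n$ determinant of dressed propagators. Each of these is a free propagator, bounded by $\max_i\|f_i\|_2^2$, plus a term $\pm\langle g,(1+Q)^{-1}\vartheta g'\rangle$. This identity holds as a power series in a factor $z$ multiplying $V$. It extends to $z=1$ by analytic continuation along $[0,1]$, using (III.1).

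The functions $g$ and $g'$ have the form
$$
w_s(x)\int e^{\pm ik\cdot x-r|e(k)|}\,\tilde f(k)\,dk
$$
Here $r$ is the distance from $s$ to one end of $I$, and $|\tilde f|\le|f_i|$ for some $i$. The $k$ integral is $O\big((1+r)^{-1}\big)$, uniformly in $x$ and $y$. So $g$ and $g'$ are bounded in $L^2(I\times\mathbb R^d)$, independently of $I,X,y,\Lambda$. Now apply (III.1). ∎

## IV. Heavy Impurities

In this section $V$ is as in Theorem I.5. We show that the impurity behaves as if it were static up to times of order $M$, apart from logarithmic factors, and that it spreads from then on. Set
$$
[u]_I^2=\iint_{I\times I}|u(s)-u(s')|^2\,\min\{|s-s'|^{-3/2},|s-s'|^{-2}\}\,ds\,ds'
$$

**Lemma IV.1** *For every path $X$, unit vector $n$ and real continuous function $u$ on $I$,*
$$
\Big|\frac{d^2}{da^2}F_I(X+a\,u\,n)\Big|\le\text{const}\,\lambda^2\,[u]_I^2
$$

**Proof:** It suffices to consider $a=0$. Let $\mathcal Y(u,u')$ be the second derivative of $F_I$ at $X$ in the directions $un$ and $u'n$.

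We differentiate $F_I=\sum_{r\ge2}\frac{(-1)^{r-1}}{r}\operatorname{tr}Q^r$ term by term. This is allowed because $V\in C_0^2$. Indeed, the proof of Lemma III.1 also applies to the weight $w+|\nabla^2V|^{1/2}$, so the differentiated terms are locally uniformly $O\big(r^2(\text{const}\,\lambda)^r\big)$.

The two derivatives act either on different vertices or on the same vertex. Therefore
$$
\mathcal Y(u,u')=-\iint u(s)\,u'(s')\,\Pi(s,s')\,ds\,ds'+\int u(s)\,u'(s)\,\rho(s)\,ds
$$
with some integrable $\rho$ and the symmetric, integrable function
$$
\Pi(s,s')=\operatorname{tr}\big(\vartheta'_s\,\mathcal G(s,s')\,\vartheta'_{s'}\,\mathcal G(s',s)\big)\qquad
\mathcal G=K(1+\vartheta K)^{-1}\qquad
\vartheta'_s=\frac{n\cdot\nabla V}{w^2}(\cdot-X_s)
$$
Translation invariance gives $\mathcal Y(u^2,1)=0$. Subtracting this eliminates $\rho$ and leaves
$$
\mathcal Y(u,u)=\tfrac12\iint\big(u(s)-u(s')\big)^2\,\Pi(s,s')\,ds\,ds'
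$$
Since we may take $|\vartheta'_s|\le1$, this is at most $\frac12\|[u,\mathcal G]\|_{HS}^2$ in modulus. Finally $[u,\mathcal G]=(1+K\vartheta)^{-1}[u,K](1+\vartheta K)^{-1}$, and Lemmas III.1 and III.2 apply. ∎

**Corollary IV.2**

*a) $|F_I(X)-F_I(0)|\le\text{const}\,\lambda^2[X]_I^2$.*

*b) If $M\ge1$, then $m(M)\le\text{const}$.*

**Proof:** a) As $V$ is radial, $F_I$ is unchanged when one coordinate of the path changes sign. Scale the coordinates to zero one at a time. In each step the first derivative vanishes at zero, and Lemma IV.1 bounds the second.

b) This is a second difference argument of the Mermin–Wagner type, as in [P]. Let $\tau=M$. Let $u$ be $0$ on $[0,\tau]$, linear on $[\tau,2\tau]$ and $1$ on $[2\tau,3\tau]$. Then $[u]^2_{[0,3\tau]}\le\text{const}$.

Write $X=X'+uY$ with $Y=X_{2\tau}-X_\tau$. Under Wiener measure, $X'$ and $Y$ are independent. Given $X'$, the density $p(y)$ of $Y$ under $\nu_{[0,3\tau]}$ is therefore proportional to
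$$
\exp\big(-\tfrac12|y|^2+F_{[0,3\tau]}(X'+uy)\big)
$$
By Lemma IV.1, $p(y+z)\,p(y-z)\ge p(y)^2e^{-b|z|^2}$ with $b=1+\text{const}\,\lambda^2$. Hence
$$
1\ge\int\sqrt{p(y+z)\,p(y-z)}\,dz\ge p(y)\,(2\pi/b)^{d/2}
$$
Now average over the part of $X'$ in $[\tau,2\tau]$. ∎

**Proof of Theorem I.5** (assuming Theorem A.1): Let $M$ be large, and let $t_0=2^{j_0}$ be the largest power of two below $M/(\log M)^2$. Write $[X]^2=[X]^2_{[-t_0,t_0]}$. For $t\ge t_0$,
$$
\Delta_t-\Delta_{t_0}=\Theta\big([-t,-t_0],[-t_0,0],[0,t]\big)+\Theta\big([-t_0,0],[0,t_0],[t_0,t]\big)
$$
We bound the first term by Theorem II.4.b and the second by (II.3). Together with Corollary IV.2.a, this gives
$$
|\Delta_t(X)-\Delta_{t_0}(0)|\le\mathcal E:=\beta\Big(1+[X]^2+\sum_{j\ge j_0}\eta_j\Big)\qquad\beta=\text{const}\,\lambda^2
$$
By (II.4) and the inequality $\mathbb E_te^{-\mathcal E}\ge1/\mathbb E_te^{\mathcal E}$,
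$$
\Big|\log\frac{G_\Lambda(2t)}{G_\Lambda(t)^2}-\Delta_{t_0}(0)\Big|\le\log\mathbb E_t\,e^{\mathcal E}\tag{IV.1}
$$
By the Cauchy–Schwarz inequality, we may treat the two random terms of $\mathcal E$ separately.

For the sum of the $\eta_j$'s, apply Lemma II.8 with $\tau_0=M$. By Corollary IV.2.b, $J-j_0\le\text{const}\,\log\log M$. So
$$
\mathbb E_t\exp\Big(2\beta\sum_{j\ge j_0}\eta_j\Big)\le(\log M)^{\text{const}}
$$

We turn to $[X]^2$. Under Wiener measure, its mean $\bar m$ obeys
$$
\bar m\le\text{const}\,\frac{t_0\log t_0}{M}\le\frac{\text{const}}{\log M}
$$
The variable $[X]^2/\bar m$ is an average of squares of standard Gaussians. So $\mathbb E\,e^{[X]^2/4\bar m}\le\sqrt2$, by Jensen's inequality.

By (II.3) with $I_2=\emptyset$, the marginal of $\nu_{[0,t]}$ on $[0,t_0]$ has density at most $M^{\text{const}}$ with respect to $\nu_{[0,t_0]}$. By Corollary IV.2.a and Jensen's inequality, $\nu_{[0,t_0]}$ has density at most $\text{const}\,\exp\big(\text{const}\,[X]^2_{[0,t_0]}\big)$ with respect to Wiener measure. The same bounds hold for negative times. Thus, for a small constant $c>0$,
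$$
\mathbb E_t\,e^{c\log M\,[X]^2}\le M^{\text{const}}
$$
Hölder's inequality now gives $\mathbb E_t\,e^{2\beta[X]^2}\le\text{const}$.

The right hand side of (IV.1) is therefore at most $\text{const}\,\log\log M$. Let $\Lambda\to\infty$ and then $t\to\infty$. By Lemma II.1,
$$
-\log Z=f(2t_0)-2f(t_0)+O(\log\log M)\qquad\text{where}\qquad f(t)=\log\langle\Omega,e^{-t(T+W)}\Omega\rangle
$$
Since $\log t_0/\log M\to1$, Theorem A.1 completes the proof. ∎

## Appendix A: The Static Impurity

Here we prove the form of the Nozières–De Dominicis law [ND] that was used in §IV. We compare the static problem with a model whose determinant is Cauchy's. The use of that determinant goes back to [A2].

**Theorem A.1** *Let $V$ be as in Theorem I.5. As $n\to\infty$ through powers of two,*
$$
f(2n)-2f(n)=(\gamma+o(1))\log n
$$

**Proof:** For $X=0$ the kernel of $Q$ depends only on $\tau=s-s'$. Set $\Gamma=\Gamma_0$. By Lemmas I.1 and III.2,
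$$
Q(\tau)=B\,\frac{1_{|\tau|\ge1}}\tau+Q'(\tau)\qquad B=\vartheta\,\Gamma^*\Gamma\qquad
\|Q'(\tau)\|_{HS}\le\text{const}\,\lambda\min\{|\tau|^{-3/4},|\tau|^{-3/2}\}
$$
The operator $B$ is trace class.

We use the following continuity property. Let $\chi$ be linear on $I_2$, with $|I_2|>0$. The right hand side of (III.2) converges along any sequence of operators $Q$, of norm at most $\frac12$, such that

- $Q$ and $Q^*$ converge strongly, and
- $[\chi,Q]$ converges in Hilbert–Schmidt norm.

By dominated convergence this applies to the limit $\Lambda\to\infty$. So we take $\Lambda=\infty$ from now on, and (III.2) holds with $F_I=f(|I|)$. Set
$$
q=\int Q'(\tau)\,d\tau=\vartheta\,w\ \mathrm{p.v.}\tfrac1{e}\ w
$$
This is a Hilbert–Schmidt operator of norm $O(\lambda)$.

*Step 1 (The scaling limit).* Let the three intervals have lengths $(n,n,n)$ or $(n,2n,n)$, and rescale time by $n$. The kernel becomes $nQ(n\tau)$, on fixed intervals. This operator and its adjoint converge strongly to
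$$
Q_\infty=q\,\delta(\tau)+B\ \mathrm{p.v.}\tfrac1\tau
$$
and its adjoint. The commutators with $\chi$ converge in Hilbert–Schmidt norm. Indeed, $(\chi(s)-\chi(s'))/\tau$ is bounded, and the contribution of $Q'$ has squared norm at most
$$
\frac{\text{const}}n\int_{|\tau|\le4n}\tau^2\|Q'(\tau)\|_{HS}^2\,d\tau=O\Big(\frac{\log n}n\Big)
$$
Thus both values of $\Theta$ converge as $n\to\infty$, to limits that depend only on $Q_\infty$.

*Step 2 (A solvable model).* Define, by power series, the small trace class operator
$$
\alpha=\tfrac1\pi\arctan\big(\pi(1+q)^{-1}B\big)
$$
Let $1+\tilde Q$ be the block Toeplitz matrix with entries
$$
(1+q)\,\frac{\tan\pi\alpha}{\pi(\alpha+j-l)}\qquad j,l\in\mathbb Z
$$
For $j\ne l$ the entry is $B(\alpha+j-l)^{-1}$. Hence
$$
\tilde Q_{jl}=B\,\frac{1_{j\ne l}}{j-l}+\tilde Q'_{j-l}\qquad\qquad\|\tilde Q'_j\|_{HS}\le\frac{\text{const}\,\lambda}{1+j^2}
$$
The partial fraction expansion of the cotangent gives $\sum_j\tilde Q'_j=q$.

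Regard $\tilde Q$ as the integral operator with kernel $\tilde Q_{\lfloor s\rfloor\lfloor s'\rfloor}$. It has norm $O(\lambda)$. After rescaling by $n$, it and its adjoint converge strongly to $Q_\infty$ and $Q_\infty^*$, as one checks on smooth functions. The kernel of its commutator with $\chi$ is uniformly bounded and converges almost everywhere. So the two values of $\Theta$ for $\tilde Q$ have the same limits as in Step 1.

Let $\tilde f(n)$ be the logarithm of the regularized determinant of the $n\times n$ section of $1+\tilde Q$. Cauchy's determinant formula gives, for small $z\ne0$,
$$
\det\Big[\frac{z}{z+j-l}\Big]_{j,l=1}^n=\prod_{r=1}^{n-1}\Big(1-\frac{z^2}{r^2}\Big)^{-(n-r)}
$$
Taking logarithms and expanding in powers of $z$, we may substitute $\alpha$ for $z$ and take the trace. The block diagonal factors and the regularization only contribute a multiple of $n$. Thus
$$
\tilde f(n)=cn-\sum_{r=1}^{n-1}(n-r)\operatorname{tr}\log\big(1-\tfrac{\alpha^2}{r^2}\big)
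$$
with $c$ independent of $n$, and
$$
\tilde f(2n)-2\tilde f(n)=-\sum_{r=1}^{2n-1}\min\{r,2n-r\}\operatorname{tr}\log\big(1-\tfrac{\alpha^2}{r^2}\big)=\operatorname{tr}\alpha^2\,\log n+O(1)
$$

*Step 3 (Comparison).* Writing the lengths of the intervals as the arguments of $\Theta$,
$$
\big[f(4n)-2f(2n)\big]-\big[f(2n)-2f(n)\big]=\Theta(n,2n,n)+2\,\Theta(n,n,n)
$$
The same identity holds for $\tilde f$. By Steps 1 and 2, the difference of the two right hand sides tends to zero. Summing over powers of two,
$$
f(2n)-2f(n)=\big(\operatorname{tr}\alpha^2+o(1)\big)\log n
$$

It remains to identify $\operatorname{tr}\alpha^2$. The powers of $(1+q)^{-1}B$ have the same traces as the powers of the self-adjoint operator $\mathcal R=\Gamma(1+q)^{-1}\vartheta\,\Gamma^*$ on $L^2(S^{d-1})$. This is the reaction matrix at the Fermi energy. By stationary scattering theory [Y], the scattering matrix is $(1-i\pi\mathcal R)(1+i\pi\mathcal R)^{-1}$. So the eigenvalues of $\pi\mathcal R$ are $-\tan\delta_j$, and $\operatorname{tr}\alpha^2=\gamma$. ∎

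## References

[A1] P. W. Anderson, **Infrared catastrophe in Fermi gases with local scattering potentials**, Phys. Rev. Lett. 18 (1967), 1049–1051.

[A2] P. W. Anderson, **Ground state of a magnetic impurity in a metal**, Phys. Rev. 164 (1967), 352–359.

[BC] S. G. Bobkov, G. P. Chistyakov, **Bounds on the maximum of the density for sums of independent random variables**, J. Math. Sci. 199 (2014), 100–106.

[CZ] H. Castella, X. Zotos, **Exact calculation of spectral properties of a particle interacting with a one-dimensional fermionic system**, Phys. Rev. B 47 (1993), 16186.

[FKT] J. Feldman, H. Knörrer, E. Trubowitz, **Particle–hole ladders**, Commun. Math. Phys. 247 (2004). Numbering refers to the preprint of 2002.

[GKM] M. Gebert, H. Küttler, P. Müller, **Anderson's orthogonality catastrophe**, Commun. Math. Phys. 329 (2014), 979–998.

[GKMO] M. Gebert, H. Küttler, P. Müller, P. Otte, **The exponent in the orthogonality catastrophe for Fermi gases**, J. Spectr. Theory 6 (2016), 643–683.

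[GL] M. Griesemer, U. Linden, **Stability of the two-dimensional Fermi polaron**, Lett. Math. Phys. 108 (2018), 1837–1849.

[GNRC] J. Gavoret, P. Nozières, B. Roulet, M. Combescot, **Optical absorption in degenerate semiconductors**, J. Physique 30 (1969), 987.

[JMPP] M. Jeblick, D. Mitrouskas, S. Petrat, P. Pickl, **Free time evolution of a tracer particle coupled to a Fermi gas in the high-density limit**, Commun. Math. Phys. 356 (2017), 143–187.

[LMS] J. Lőrinczi, R. A. Minlos, H. Spohn, **The infrared behaviour in Nelson's model of a quantum particle coupled to a massless scalar field**, Ann. Henri Poincaré 3 (2002), 269–295.

[MRT] E. Müller-Hartmann, T. V. Ramakrishnan, G. Toulouse, **Localized dynamic perturbations in metals**, Phys. Rev. B 3 (1971), 1102.

[MS] T. Moser, R. Seiringer, **Energy contribution of a point-interacting impurity in a Fermi gas**, Ann. Henri Poincaré 20 (2019), 1325–1365.

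[ND] P. Nozières, C. T. De Dominicis, **Singularities in the X-ray absorption and emission of metals III**, Phys. Rev. 178 (1969), 1097–1107.

[P] C.-E. Pfister, **On the symmetry of the Gibbs states in two dimensional lattice systems**, Commun. Math. Phys. 79 (1981), 181–188.

[RK] A. Rosch, T. Kopp, **Heavy particle in a d-dimensional fermionic bath: a strong coupling approach**, Phys. Rev. Lett. 75 (1995), 1988.

[S] B. Simon, *Trace Ideals and Their Applications*, 2nd edition, AMS (2005).

[SWSZ] A. Schirotzek, C.-H. Wu, A. Sommer, M. W. Zwierlein, **Observation of Fermi polarons in a tunable Fermi liquid of ultracold atoms**, Phys. Rev. Lett. 102 (2009), 230402.

[Y] D. R. Yafaev, *Mathematical Scattering Theory: General Theory*, AMS (1992).

## Notation

| Symbol | Meaning | Defined in |
|---|---|---|
| $C,\ \sigma$ | fermion propagator, Fourier transform of the Fermi surface | before Lemma I.1 |
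| $w,\ \lambda$ | weight dominating $V$, small parameter | Hypothesis I.2 |
| $G,\ E,\ Z$ | Green's function, energy, residue | Definition I.3 |
| $D_I,\ K,\ Q,\ \vartheta$ | determinant and kernels along a path | Definition II.2 |
| $\eta$ | spatial decay of the bubble | before (II.2) |
| $F_I,\ \Theta$ | $\log D_I$, coupling across a middle interval | Theorem II.4 |
| $\nu_I,\ m(\tau)$ | path measure, maximal conditional density | Definition II.5 |
| $\mathbb E_t,\ \eta_j$ | product expectation, bubble of scale $j$ | before Lemma II.8 |
| $\Delta_t$ | coupling of past and future | before (II.4) |
| $[u]_I$ | seminorm on paths | before Lemma IV.1 |
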